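# Delocalization of two-dimensional random band matrices at bandwidth $(\log N)^{1/2+\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all bulk eigenvectors of the two-dimensional Gaussian block band matrix are delocalized when $W\ge(\log N)^{1/2+\varepsilon}$. The localization length is therefore at least $\exp(W^{2-\varepsilon})$. This reaches the exponent in the conjectured lower bound $\exp(cW^2)$ and improves the bound $\exp(W^{1-\varepsilon})$ of Lai and Yang.

## 1. The result

Let $\mathbb T=(\mathbb Z/L\mathbb Z)^2$, $L\ge3$, with graph distance $|a-b|$. Put $S_{ab}=\frac15\mathbf 1_{|a-b|\le1}$, $n=W^2$ and $N=nL^2$. The Hermitian matrix $H$ acts on $\mathbb C^{\mathbb T}\otimes\mathbb C^n$. Up to symmetry its entries are independent centered Gaussians, real on the diagonal and complex elsewhere, with variance $S_{ab}/n$ in block $(a,b)$. Let $P_a$ be the projection onto block $a$. This is the model of [1, 2].

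**Previous results.** Dubova, K. Yang, Yau and Yin [2], extending Yau and Yin [3], proved bulk delocalization for $W\ge N^c$. The best result I know of is due to Lai and F. Yang [1]. They prove $\|\psi\|_\infty^2\lesssim(\log W)^{10}(\log N)^2/N$ for polylogarithmic $W\ge(\log N)^{1+\varepsilon}$. They also show that the uniform entrywise local law fails for $(\log N)^{1/2}\le W\le(\log N)^{1-\varepsilon}$. The conjectured threshold stated in [1] is $W\asymp\sqrt{\log N}$.

**Theorem.** Fix $\kappa\in(0,2)$, $\varepsilon\in(0,1/10)$ and $A>0$. Suppose that $W\ge(\log N)^{1/2+\varepsilon}$ and $N$ is sufficiently large. With probability at least $1-N^{-A}$, every unit eigenvector $\psi$ of $H$ with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies
$$\|\psi\|_\infty^2\le\max_a\|P_a\psi\|^2\le C\,W^4\,N^{-1+W^{-1+\varepsilon}}.$$

In particular $\|\psi\|_\infty^2\le N^{-1+o(1)}$ whenever $(\log N)^{1/2+\varepsilon}\le W\le N^{o(1)}$. Take $L=\lfloor\exp(W^{2-\varepsilon'})\rfloor$ with $\varepsilon'>0$ small. Then every set carrying half the mass of a bulk eigenvector has diameter at least $L^{1-o(1)}$. This is the claimed bound on the localization length.

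The new range is $(\log N)^{1/2+\varepsilon}\le W\le(\log N)^{1+o(1)}$. In the range of [1], their bound is sharper by logarithmic factors. A correction of the form $N^{c/W}$ is suggested by the theory of weak multifractality [7]. I do not prove localization for smaller $W$, and I do not claim that the exponent $1/2$ is optimal.

**Method.** The proof has three main ingredients.

1. We use a Brownian flow whose spectral parameter is random, site dependent and self-consistent. The squared resolvent then defines an exact Markov kernel. This kernel solves a Riccati equation up to errors of size $n^{-1+o(1)}$ per scale, and there are $O(\log N)$ scales.
2. We prove estimates off exceptional sets of sites, by testing on tuples of sites.
3. A logarithmic modulus of continuity for the Markov chain makes the fluctuations summable over scales.

Resolvent flows come from [1–4]. Ours is the Gaussian-to-free interpolation, in the spirit of [5, 6]. From [1] I take two devices: the use of Ward's identity in matrix variances, and the subtraction of constants from test functions. Ingredient 2 is a form of Maurey's empirical method, and ingredient 3 is a discrete Courant–Lebesgue argument.

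## 2. A self-consistent flow

Write $\operatorname{tr}=n^{-1}\operatorname{Tr}$ and $|X|_2^2=\operatorname{tr}X^*X$, so that $\|X\|\le\sqrt n\,|X|_2$. A function $f$ on $\mathbb T$ is identified with $\sum_af(a)P_a$.

Fix $|E|\le2-\kappa$. Put $m=(-E+i\sqrt{4-E^2})/2$ and $\bar\rho=\operatorname{Im}m$. For $0\le s\le s_*=2\log L$, let $r=e^{-s}$ and $\mathbf r=rS$.

An *edge* is a pair $e=\{a,b\}$ with $S_{ab}>0$, loops included. Let $(V_\alpha)_{\alpha\in e}$ be an orthogonal basis of the Hermitian matrices supported on the blocks of $e$, with $\operatorname{Tr}V_\alpha^2=\mathbf r_{ab}/n$. Set $H_0=0$ and $dH_s=\sum_\alpha V_\alpha\,dB_\alpha$, with independent real Brownian motions $B_\alpha$. Then $H_{s_*}$ has the law of $\sqrt{1-L^{-2}}\,H$.

We follow the solution of
$$G=(H_s-E-\mathbf rg)^{-1},\qquad g(a)=\operatorname{tr}P_aG,\tag{2.1}$$
starting from $G=m$.

### Normalization

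Define
$$\rho=\operatorname{Im}g,\quad\eta=\mathbf r\rho,\quad\pi_a=\rho_a\eta_a,\quad\pi_{ab}=\rho_a\mathbf r_{ab}\rho_b,\quad\hat S_{ab}=\pi_{ab}/\pi_a.$$
Integrals and $L^p$ norms refer to $\pi$, and $\dagger$ denotes transposition with respect to $\pi$. The kernel $\hat S$ is Markov and reversible. Put
$$R=\eta^{1/2}G\eta^{1/2},\qquad\Delta_a=P_a/\pi_a,\qquad\langle X\rangle(a)=\operatorname{tr}\Delta_aX.$$
Since $R^{-1}+i$ is Hermitian, $\|R\|\le1$ and $RR^*=R^*R=\operatorname{Im}R$. Also $\langle\operatorname{Im}R\rangle=1$.

Let $T_{ab}=\operatorname{tr}P_aGP_bG^*$ and $T^+_{ab}=\operatorname{tr}P_aGP_bG$. Set
$$k(a,b)=\frac{T_{ab}}{\rho_a\rho_b}=|\Delta_a^{1/2}R\Delta_b^{1/2}|_2^2,\qquad\hat k=k+k^\top,\qquad(k*k)(a,b)=\int k(a,\cdot)\,\hat Sk(\cdot,b)\,d\pi.$$
All rows and columns of $k$ integrate to one. The operators
$$K=\rho^{-1}T\mathbf r\rho,\qquad K^+=\rho^{-1}T^+\mathbf r\rho$$
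satisfy $Kf=\langle R(\hat Sf)R^*\rangle$ and $K^+f=\langle R(\hat Sf)R\rangle$. Thus $K$ is Markov with invariant measure $\pi$.

The linearization of (2.1) is conjugate to $1-K^+$. By the implicit function theorem, the solution continues while $\rho>0$ and $\Gamma=(1-K^+)^{-1}$ exists.

Transposing $H_s$ preserves its law and $g$, and transposes $k$. Every estimate below therefore has a transposed version.

### The stochastic equation

Regard $G$ locally as a function of $H$ and the edge variables $\mathbf r_e$. Let $\partial_\alpha$ be the derivative in direction $V_\alpha$. The generator is $\mathcal L=\sum_e\mathcal L_e$, where
$$\mathcal L_e=\tfrac12\sum_{\alpha\in e}\partial_\alpha^2-\mathbf r_e\,\partial/\partial\mathbf r_e.$$
With $w=E+\mathbf rg$, differentiation gives $\partial_\alpha G=-G(V_\alpha-\partial_\alpha w)G$ and
$$\mathcal L_eG=\sum_{\alpha\in e}G(V_\alpha-\partial_\alpha w)G(V_\alpha-\partial_\alpha w)G+G(\mathcal L_ew)G,\qquad\mathcal L_ew=\mathbf r\mathcal L_eg-\sum_{\alpha\in e}V_\alpha GV_\alpha.$$
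The terms with two factors $V_\alpha$ cancel. Put $\hat V_\alpha=\eta^{-1/2}V_\alpha\eta^{-1/2}$ and
$$\gamma_\alpha=-\Gamma\langle R\hat V_\alpha R\rangle,\qquad\tilde\gamma_\alpha=\hat S\gamma_\alpha,\qquad\mathsf N_\alpha=\hat V_\alpha-\tilde\gamma_\alpha,$$
$$\mathcal W^e=\sum_{\alpha\in e}\big(\tilde\gamma_\alpha R\tilde\gamma_\alpha-\hat V_\alpha R\tilde\gamma_\alpha-\tilde\gamma_\alpha R\hat V_\alpha\big),\quad\beta^e=\Gamma\langle R\mathcal W^eR\rangle,\quad\mathcal U^e=\mathcal W^e+\hat S\beta^e.$$
Taking block traces and solving for the derivatives of $g$ gives
$$\partial_\alpha g=\rho\gamma_\alpha,\quad\mathcal L_eg=\rho\beta^e,\quad\eta^{1/2}(\partial_\alpha G)\eta^{1/2}=-R\mathsf N_\alpha R,\quad\eta^{1/2}(\mathcal L_eG)\eta^{1/2}=R\,\mathcal U^eR.\tag{2.2}$$
Omitting the index $e$ means summing over all edges.

For $e=\{c,c'\}$, the $\hat V_\alpha$ are orthogonal with $\operatorname{Tr}\hat V_\alpha^2=\pi_{cc'}/(n\pi_c\pi_{c'})$. Hence
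$$\sum_\alpha\hat V_\alpha X\hat V_\alpha=\hat S\langle X\rangle,\qquad\sum_{\alpha\in e}|\operatorname{tr}\hat V_\alpha XY|^2\le\frac1n\sum_{(c,c')}\pi_{cc'}\langle XX^*\rangle(c)\,\langle Y^*Y\rangle(c').\tag{2.3}$$
The last sum is over the orientations of $e$.

## 3. The bootstrap

Put
$$M=n^{\varepsilon/10},\qquad\delta=M^{-1/10},\qquad D=\lceil\log^2n\rceil.$$
The hypothesis gives $s_*\le\log N\le n/M^{10}$. Constants may depend on $\kappa$, $\varepsilon$ and fixed exponents. We write $X\prec Y$ if $|X|\le n^\theta Y$ for every fixed $\theta>0$ and all large $n$, uniformly in the other variables.

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $N^Ce^{-n/M^3}$. A continuous martingale with quadratic variation at most $v$ moves by at most $2\sqrt{vn/M^3}$, w.o.p.

**Geometry.** Let $\ell=\ell_s=e^{\lfloor s\rfloor/2}$, $d(a,b)=(1+|a-b|)/\ell$ and $[a,b]=1+d(a,b)$. For sets, take minima.

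Partition $\mathbb T$ into a grid $\mathcal Q_s$ of rectangular *boxes*, depending only on $\lfloor s\rfloor$. The sides are comparable to $\ell$, and the union of two adjacent boxes has diameter at most $\ell$. For $\ell<40$, the boxes are single sites. Let $Q^+$ be $Q$ together with its neighbors. Assign each edge to a box containing one of its endpoints. This defines $\alpha\in Q$, $\mathcal L_Q$, $\mathcal W^Q$, and so on.

A factor $[a,Q]^{-\infty}$ means that the bound holds with $[a,Q]^{-p}$ for every fixed $p$. We often use *interpolation*: if $b\ge n^{-C}$, $X\prec b[a,Q]^C$ and $X\prec n^C[a,Q]^{-\infty}$, then $X\prec b[a,Q]^{-\infty}$.

**The decay profile.** Let
$$\omega(x)=\exp\big(-e^{\sqrt{\log(x+e)}}\big),\qquad\omega(a,b)=\omega(d(a,b)).$$
This decays faster than every power, and $\omega(3x/2)/\omega(x)\to0$. The function $\phi=-\log\omega$ is concave, with $x\phi'(x)=o(\phi(x))$. So for every $\theta>0$,
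$$\omega(x)\le C_\theta\,\omega(x+y)\,\omega(y)^{-\theta}\qquad(0\le y\le x).\tag{3.1}$$
Also $\sum_{Q'}\min(1,n^C\omega)\,\omega^{-\theta}\le C_\theta n^{2C\theta}$ for small $\theta$, where $\omega=\omega(Q,Q')$.

Together these give the **summation rule**. Consider a sum over chains of two or three links from $Q$ to $Q'$. If the longest link is $\prec\omega^p$ and the others are $\prec\min(1,n^C\omega)$, then the sum is $\prec\omega(Q,Q')^p$.

**Deterministic kernels.** Put $\Theta=(1-(1-r)S)^{-1}$ and
$$\bar K=r\Theta S,\quad\bar K^+=\frac{rm^2S}{1-(1-r)m^2S},\quad\bar k=\min(\bar\rho^{-2}\Theta,D),\quad\bar h=\bar kS,\quad\bar\pi_a=r\bar\rho^2,$$
where the minimum is entrywise. Then $\dot\Theta=r\Theta S\Theta$, and both $\bar K$ and $\bar K^+$ solve $\dot X=X^2-X$.

We use the standard random walk bounds
$$\Theta\le C\big(1+\log_+\tfrac1d\big)e^{-cd},\qquad|\nabla\Theta|\le\frac{C}{\ell d}e^{-cd},\qquad\bar h(a,b)\ge c\ \text{ for }|a-b|\le\ell.\tag{3.2}$$
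Here $\nabla$ is a nearest-neighbor difference. These bounds follow by summing Gaussian heat kernel estimates; see [1, Lemma 2.7] for the upper bounds. Also, $(1-tm^2S)^{-1}$ decays exponentially in $|a-b|$, uniformly for $t\in[0,1]$, because the symbol of $1-tm^2S$ is bounded away from zero.

**Bounds off exceptional sets.** For $u\ge0$ and $b>0$, write
$$u\sqsubseteq b\quad\text{if}\quad\|(u/b-1)_+\|_{L^2(Q)}\le n^{-100}\ \text{ for every box }Q.$$
This condition is convex in $u$. For $z\ge0$ it implies
$$\int_Qu\,\hat Sz\,d\pi\le b\int_Q\hat Sz\,d\pi+b\,n^{-100}\|z\|_{L^2(Q^+)}.\tag{3.3}$$

**The conditions at time $s$.**

- **(A)** $|\log\rho_s(a)-\log\rho_{s'}(a)|\le\delta^3(1+s-s')$ for all $a$ and all $s'\le s$.
- **(B)** $\frac12\le\pi(Q)/\bar\pi(Q)\le2$ for every box. In particular $\pi(Q)\asymp1$.
- **(C)** $\hat k\le n^{10}(1+d^{-1/100})\omega^2$ pointwise, and $\mathcal Z_s\le\log n$, where
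$$\mathcal Z_s=\max_{Q,Q',\,b\in Q'}\omega(Q,Q')^{-2}\iint1_Q(a)\,\hat k(a,c)\,(1_{Q'}+\Delta_b/n)(c)\,d\pi(a)\,d\pi(c).$$
- **(D)** Every row and column of $|k-\bar k|$ is $\sqsubseteq\delta$, and $\|K^+-\bar K^+\|_{\infty\to\infty}\le\delta$.
- **(E)** For every unit vector $\xi$, the function $U_\xi(a)=\|P_aR\xi\|^2/\pi_a$ satisfies $U_\xi\sqsubseteq D^4$. Moreover, $\|(U_\xi/(6M)-1)_+\|_{L^2(Q)}\le n^{-2000}$ for every box.

Since $R^{-1}R^*$ is unitary, (E) also holds for $R^*$. By convexity, both bounds in (E) extend to $\langle RXR^*\rangle/\operatorname{tr}X$ and $\langle R^*XR\rangle/\operatorname{tr}X$ for nonzero $X\ge0$. We always have $U_\xi\le n$.

All five conditions hold strictly at $s=0$. Let $\tau$ be the supremum of those $t\le s_*$ for which the solution exists and (A)–(E) hold on $[0,t)$.

**Proposition.** W.o.p., $\tau=s_*$.

Section 4 bounds $\gamma$, $\beta$ and $\Gamma$ before $\tau$. Thus $g$ extends to $\tau$ with $\rho>0$, and the solution continues beyond $\tau$. Sections 5–9 show that, w.o.p., (A)–(E) hold strictly on $[0,\tau]$. The quantities involved are right-continuous, so the Proposition follows. All martingales below are stopped at $\tau$.

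## 4. Deterministic consequences

In this section $s<\tau$.

**Lemma 1.** For $x\le1$ and fixed $p$,
$$\pi\{b:d(a,b)\le x\}\le Cx,\qquad\|\hat k(a,\cdot)\|_{L^4(Q)}\le Cn^{10}\omega(a,Q)^2,\tag{4.1}$$
$$\|\hat k(a,\cdot)\|_{L^2(Q)}\prec[a,Q]^{-\infty},\qquad\|(k-\bar k)(a,\cdot)\|_{L^2(Q)}\prec\delta[a,Q]^{-\infty},\tag{4.2}$$
$$\|(\hat S-S)\bar k(a,\cdot)\|_{L^1}\prec\delta^3,\qquad\sum_b|K_{ab}-\bar h(a,b)\pi_b|\prec\delta,\tag{4.3}$$
$$\sum_b(|\Gamma_{ab}|+|\Gamma^\dagger_{ab}|)[a,b]^p\prec1.\tag{4.4}$$

*Proof.* If the ball in (4.1) is nonempty, choose $s'\le s$ with $\ell_{s'}\asymp x\ell_s$. By (B), its $\pi_{s'}$-mass is at most $C$. By (A), $\pi_s\le Ce^{-(s-s')/2}\pi_{s'}$. This proves the first bound. It makes $d^{-1/2}$ integrable on each box, so (C) gives the second. Condition (D) and interpolation then give (4.2).

If $s\le D$, then $\hat S_{ab}=S_{ab}(1+O(\delta^3D))$ by (A). If $s>D$, then (3.2) gives $|(\hat S-S)\bar k(a,\cdot)|\le C(\ell d)^{-1/2}e^{-cd}$. Either case gives the first part of (4.3). The second part follows from $K_{ab}=\pi_b\,(\hat Sk(a,\cdot))(b)$.

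Finally, $|K^+_{ab}|\le\pi_b(\hat S\hat k(a,\cdot))(b)$. So (D), (4.2) and Hölder's inequality give $\sum_b|K^+-\bar K^+|_{ab}[a,b]^p\le\delta^{1/2}$. The matrix
$$(1-\bar K^+)^{-1}=(1-(1-r)m^2S)(1-m^2S)^{-1}$$
decays exponentially. A Neumann series now bounds $\Gamma$. For the transpose, use $\Gamma^\dagger f=f+\hat S\Gamma\langle RfR\rangle$. ∎

Fix a box $Q$. A *word* is a product $R_1\phi_1R_2\cdots\phi_{i-1}R_i$ with $1\le i\le4$, each $R_l\in\{R,R^*\}$, and functions $|\phi_l|\le C[\cdot,Q]^{10}$. A family of functions $(\chi_\alpha)_{\alpha\in Q}$ is *small* if
$$\sum_{\alpha\in Q}|\chi_\alpha(a)|^2\prec n^{-1}[a,Q]^{-\infty}.$$

**Lemma 2.** Let $X,Y$ be words. The families $\langle X\hat V_\alpha Y\rangle$, $\gamma_\alpha$ and $\tilde\gamma_\alpha$ are small. If $(\chi_\alpha)$ is small, so is $\langle X\chi_\alpha Y\rangle$.

*Proof.* By (C), $\|1_{Q'}R1_{Q''}\|\le\min(1,n\omega(Q',Q''))$. Schur's test gives $\|[\cdot,Q]^pR[\cdot,Q]^{-p}\|\prec1$ for each fixed real $p$. With (4.2), this yields
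$$|[\cdot,Q]^pX\Delta_a^{1/2}|_2\prec[a,Q]^{p+30}.\tag{4.5}$$
The last assertion follows from $|\langle X\chi_\alpha Y\rangle(a)|\le|\Delta_a^{1/2}X\chi_\alpha|_2\,|Y\Delta_a^{1/2}|_2$.

We claim that $\|\langle X\Delta_aX^*\rangle\|_{L^2(Q^+)}\prec[a,Q]^{-\infty}$. For a one-letter word this is (4.2). Otherwise write $X\Delta_a^{1/2}=R_1Z$. Condition (E) and (4.5) bound the norm by $\prec[a,Q]^{60}$. On the other hand, for $b\in Q^+$,
$$|\Delta_b^{1/2}R_1Z|_2\le\sqrt n\,|\Delta_b^{1/2}R_1[\cdot,Q]^p|_2\,|[\cdot,Q]^{-p}Z|_2\prec\sqrt n\,[a,Q]^{30-p}.$$
Interpolation proves the claim.

Now (2.3) and Cauchy–Schwarz show that $\langle X\hat V_\alpha Y\rangle$ is small. By (4.4), so are $\gamma_\alpha$ and $\tilde\gamma_\alpha$. ∎

**Lemma 3.** For fixed $p$,
$$|1_{Q'}\mathcal W1_{Q''}|_2\prec\frac{\omega(Q',Q'')}n,\qquad|\mathcal W^Q[\cdot,Q]^p|_2+\|[\cdot,Q]^p\beta^Q\|_{L^2}\prec\frac1n,\qquad\|\mathcal W\|+\|\beta\|_\infty\prec\frac1{\sqrt n}.$$

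*Proof.* For $e=\{c,c'\}$, write $|x|_e^2=\sum_{\alpha\in e}|x_\alpha|^2$. By (2.3),
$$|\langle R\hat VR\rangle(a)|_e\le\sqrt{\pi_{cc'}/n}\,\big(\hat k(a,c)+\hat k(a,c')\big).$$
Using $\Gamma=1+\Gamma K^+$, (4.2) and (4.4), we get
$$|\tilde\gamma(a)|_e\prec\sqrt{\pi_{cc'}/n}\;q_a(c,c'),\qquad q_a(c,c')=1+\sum_{a'}\hat S_{aa'}\big(\hat k(a',c)+\hat k(a',c')\big).$$
By orthogonality of the $\hat V_\alpha$, the $(c,c')$ block of $\sum_\alpha\tilde\gamma_\alpha(a)\hat V_\alpha$ has norm $\prec q_a\pi_{cc'}/(n\sqrt{\pi_c\pi_{c'}})$. Multiply by $P_{c'}RP_a$, sum over $c'$ and apply Jensen's inequality. This gives
$$\Big|1_{Q'}\sum_{\alpha\in Q}\hat V_\alpha R\tilde\gamma_\alpha1_{Q''}\Big|_2^2\prec\frac1{n^2}\sum_{a\in Q''}\sum_{c\in Q',\,c'}\pi_a\pi_{cc'}\,q_a(c,c')^2\,k(c',a).$$

On these edges $q_a\le CD+q'$, where $\|q'\|_2\le n^{-99}$ and $\|q'\|_4\le Cn^{10}$. Condition (C) bounds the contribution of $CD$. Hölder's inequality and (4.1) bound that of $q'$. So the last sum is $\prec\omega(Q',Q'')^2$. The left side vanishes unless $Q'\subset Q^+$.

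The term $\tilde\gamma_\alpha R\hat V_\alpha$ is symmetric. For $\sum_{\alpha\in Q}\tilde\gamma_\alpha R\tilde\gamma_\alpha$, apply Lemma 2 to each block. Altogether,
$$|1_{Q'}\mathcal W^Q1_{Q''}|_2\prec n^{-1}\omega(Q',Q'')\big([Q,Q']^{-\infty}+[Q,Q'']^{-\infty}\big).$$
Summation and Schur's test give the three bounds on $\mathcal W$ and $\mathcal W^Q$.

Finally, $|\langle RXR\rangle(a)|\le|XR\Delta_a^{1/2}|_2\le\|X\|$. Hence $\|[\cdot,Q]^p\langle R\mathcal W^QR\rangle\|_{L^2}\le|\mathcal W^QR[\cdot,Q]^p|_2\prec1/n$. The bounds on $\beta$ and $\beta^Q$ follow from (4.4) and Schur's test. ∎

## 5. Improving (A), (B) and (C)

### Conditions (A) and (B)

By Lemmas 2 and 3, $\log\rho(a)$ has drift $\prec n^{-1/2}$ and quadratic variation rate $\prec n^{-1}$. Its increments over unit intervals are therefore at most $M^{-1}$, w.o.p. This improves (A).

Next, $\mathcal L\pi=-\pi+\sum_Q\pi^Q$, where
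$$\frac{\partial_\alpha\pi}{\pi}=\operatorname{Im}(\gamma_\alpha+\tilde\gamma_\alpha),\qquad\frac{\pi^Q}{\pi}=\operatorname{Im}(\beta^Q+\hat S\beta^Q)+\sum_{\alpha\in Q}\operatorname{Im}\gamma_\alpha\operatorname{Im}\tilde\gamma_\alpha.$$
Thus, for every function $z$,
$$\sum_Q\Big|\sum_a\pi^Q_az_a\Big|\prec\frac1n\sum_Q\sup_Q|z|,\qquad\sum_\alpha\Big|\sum_a\partial_\alpha\pi_a\,z_a\Big|^2\prec\frac1n\sum_Q\sup_Q|z|^2.\tag{5.1}$$

Fix $t$ and a deterministic $h$ with $|h|\le1$, supported in one box of $\mathcal Q_t$. Put $\lambda=e^{s-t}$. The support meets $O(1/\lambda)$ boxes of $\mathcal Q_s$. So $\lambda\int h\,d\pi_s$ has drift $\prec1/n$ and quadratic variation rate $\prec\lambda/n$. Hence, w.o.p. on $\{t\le\tau\}$,
$$\Big|\int h\,d\pi_t-\int h\,d\bar\pi_t\Big|\le M^{-1}.\tag{5.2}$$
Taking $t$ an integer and $h=1_Q$, and then using (A), improves (B).

### The bound on $\mathcal Z$

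Work in an interval $[i,i+1)$, with $i$ an integer. Fix $Q$, $Q'$ and $b\in Q'$, and write $\omega=\omega(Q,Q')$. Start from $f=1_Q$ and $f'=1_{Q'}+\Delta_b/n$ at time $i$, and keep $\eta f$ and $\eta f'$ constant in time. By (A), $f$ and $f'$ stay within a factor 3 of the functions in (C). Put
$$X=f^{1/2}Rf'^{1/2},\qquad Z=|X|_2^2\prec\omega^2.$$

The operators $f^{1/2}R$, $Rf'^{1/2}$ and $\sqrt n\,\mathcal W$ have norm $\prec1$. Their pieces between two boxes have $|\cdot|_2$-norm $\prec\omega(\text{distance})$. Decompose products into boxes. Estimate the longest link in $|\cdot|_2$ and the others in operator norm. The summation rule and Lemmas 2 and 3 give
$$|f^{1/2}R\,\mathcal URf'^{1/2}|_2^2+\sum_\alpha|f^{1/2}R\tilde\gamma_\alpha Rf'^{1/2}|_2^2\prec\omega^2/n.\tag{5.3}$$

*Drift.* By (2.2), (2.3) and (5.3), the drift of $Z$ is at most
$$2\int\langle R^*fR\rangle\,\hat S\langle Rf'R^*\rangle\,d\pi+o(\omega^2).$$
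By (C), (D) and (3.2), the integral of a row of $\hat k$ over a box at distance $x$ is at most
$$\nu(x)=Ce^{-cx}+\min(C\delta,n^2\omega(x)^2).$$
Split the integral into boxes $Q''$. Let $x\le y$ be the distances from $Q''$ to $Q$ and $Q'$, in increasing order.

If the factor at distance $x$ comes from an indicator, bound it pointwise by $C\nu(x)$ and integrate the other factor using $\mathcal Z_s$. If it comes from $\Delta_b/n$, its integral is at most $C\nu(x)/n$, and the other factor is pointwise at most $Cn\mathcal Z_s\omega(y)^2$. In both cases the box contributes at most $C\mathcal Z_s\nu(x)\omega(y)^2$. By (3.1) with small $\theta$, the sum is at most $C\mathcal Z_s\omega^2$.

*Noise.* The martingale coefficient is $-2\operatorname{Re}\operatorname{tr}(\mathsf N_\alpha Rf'^{1/2}X^*f^{1/2}R)$. Its $\tilde\gamma$ part is controlled by (5.3). For the $\hat V$ part with $\alpha\in Q''$, use (2.3), attaching $X^*$ to the factor at distance $x$.

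The density of that factor is dominated by a function $\sqsubseteq CD^4Z$. For the indicator parts this follows from (E). For $\Delta_b/n$, use $\|X\|^2\le nZ$ and $k(\cdot,b)\sqsubseteq2D$. By (4.1), the density also has $L^2(Q''^+)$ norm at most $n^{12}Z\omega(x)^2$.

The other density has $L^1$ norm $\prec\omega(y)^2$ and $L^2$ norm at most $n^{11}\omega(y)^2$ on $Q''^+$. By (3.3), the box contributes
$$\prec n^{-1}Z\,\omega(y)^2\min(1,n^{23}\omega(x)).$$
So the quadratic variation rate of $Z$ is $\prec\omega^4/n$, and its martingale part is $o(\omega^2)$ w.o.p.

Gronwall's inequality now gives $\mathcal Z_s\le C_0(\mathcal Z_i+1)$ throughout the interval, with $C_0$ independent of $n$.

*Changing the boxes.* At time $i+1$, rescaled distances shrink by the factor $\sqrt e>3/2$. Each new box is covered by boundedly many old ones. Since $\omega(3x/2)/\omega(x)\to0$, pairs beyond a fixed large distance contribute at most $\mathcal Z_{(i+1)-}/(4C_0)$. The remaining pairs contribute at most a constant $C_1$, because rows and columns of $k$ integrate to one. Take $C_1\ge\max(1,\mathcal Z_0)$. By induction, $\mathcal Z\le2C_0C_1$ on $[0,\tau]$.

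### The pointwise bound

On $[i,i+1)$, consider $P_aGP_b/\sqrt{\rho_i(a)\rho_i(b)}$. The proof of (5.3) also applies to $f=\Delta_a/n$ and $f'=\Delta_b/n$. Moreover, (3.3), (4.1), (C) and the summation rule give $k*k\prec n\omega^2$. So this process has drift of $|\cdot|_2$-norm $\prec\sqrt n\,\omega(a,b)$, and its squared noise coefficients sum to $\prec n\omega(a,b)^2$.

Apply the martingale bound to each entry. W.o.p., the increments have $|\cdot|_2$-norm at most $n^2\omega(a,b)$. Summing over at most $n$ intervals and using (A),
$$\sqrt{k_t(a,b)}\le Cn^3\max_{i\le t}e^{\delta^3(t-i)}\omega(d_i(a,b)).$$
Since $d_i/d_t\asymp e^{(t-i)/2}$, this yields $\hat k\le Cn^6(1+d^{-1/100})\omega^2$. Thus (C) is improved.

## 6. Most diagonal blocks have large effective rank

Let $Y_a=P_a(\operatorname{Im}G)P_a/\rho_a$. Then $Y_a\ge0$ and $\operatorname{tr}Y_a=1$, so $\|Y_a\|\le n$.

**Lemma 4.** Let $t_1>D$ be an integer, $t_0=t_1-D$ and $Q\in\mathcal Q_{t_1}$. W.o.p. on $\{t_0\le\tau\}$,
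$$\pi_{t_0}\{a\in Q:\|Y_a(t_0)\|>n/M\}\le Cn^{-500}\pi_{t_0}(Q).$$

*Proof.* Put $z(a)=|\beta(a)|+\hat S|\beta|(a)+|\mathcal UR\Delta_a^{1/2}|_2$. We first show that, before $\tau$, on each current box $Q'$,
$$nz\le M^2+z',\qquad\|z'\|_{L^2(Q')}\le n^{-1900}.\tag{6.1}$$
Let $B$ be the union of the boxes within distance $M^{1/10}$ of $Q'$. Let $X=1_B\mathcal W^*\mathcal W1_B$, so that $\operatorname{tr}X\prec M^{1/5}n^{-2}$. For $a\in Q'$, the decay in (C) gives
$$n|\mathcal WR\Delta_a^{1/2}|_2\le2+n^2\langle R^*XR\rangle(a).$$
The second bound in (E) controls the right side as required. It therefore also controls $n|\langle R\mathcal WR\rangle|$.

The remaining part of $\beta$ is $\Gamma K^+\langle R\mathcal WR\rangle$. It is $\prec1/n$ everywhere, by (4.2) and the $L^2$ bound in the proof of Lemma 3. Finally, $|(\hat S\beta)R\Delta_a^{1/2}|_2^2\le\int k(\cdot,a)\hat S|\beta|^2d\pi\prec n^{-2}$, by (3.3), Lemma 3 and interpolation. This proves (6.1).

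Let $x_a=\operatorname{tr}Y_a^2\le n$. By (2.3), (4.2), Lemma 2 and $\|\Delta_a^{1/2}R\|\le\sqrt n$,
$$\sum_{\alpha\in Q'}|\partial_\alpha Y_a|_2^2\le2\sum_{\alpha\in Q'}\Big(|\Delta_a^{1/2}R\mathsf N_\alpha R\Delta_a^{1/2}|_2^2+n|\gamma_\alpha(a)|^2\Big)\prec[a,Q']^{-\infty}.$$
Likewise $|\mathcal LY_a|_2\prec\sqrt n\,z(a)+n^{-1/2}$. Consequently
$$\sum_\alpha|\partial_\alpha x_a|^2\prec x_a,\qquad|\mathcal Lx_a|\prec1+nz(a).$$

Let $\Psi(x)=(1+M^3x/n)^q$, where $q$ is the least integer with $M^q\ge n^{500}$. Then $\Psi\le Cn^{1501}$ on $[0,n]$, and $\Psi'+x\Psi''\le C(M^3/n)\Psi$. Define
$$\Phi_s=e^{s-t_1}\int_Q\Psi(x_a)\,d\pi_s(a).$$
By Itô's formula, its drift is
$$\prec\frac{M^3}n\,e^{s-t_1}\int_Q\Psi(x_a)(1+nz(a))\,d\pi_s(a).$$
By (6.1), this is at most $M^6\Phi_s/n+n^{-10}$.

The box $Q$ meets $O(e^{t_1-s})$ current boxes. The spatial decay of the noise therefore bounds the quadratic variation rate by $n^Ce^{s-t_1}$. Its integral up to $t_0$ is at most $n^Ce^{-D}$. Since $\Phi_0\le C$ and $s_*\le n/M^{10}$, we get $\Phi_{t_0}\le C$ w.o.p.

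If $\|Y_a\|>n/M$, then $x_a>n/M^2$ and $\Psi(x_a)\ge n^{500}$. Since $\pi_{t_0}(Q)\asymp e^D$, Markov's inequality completes the proof. ∎

## 7. Testing on tuples

**Lemma 5.** Let $X_t=\sum_\alpha\int_0^tX_\alpha\,dB_\alpha$ be a Hermitian $p\times p$ martingale on $[0,T_0]$. Suppose $\|\sum_\alpha X_\alpha^2\|\le\sigma^2$, and $\sum_\alpha|\xi^*X_\alpha\xi|^2\le\sigma_*^2$ for all unit $\xi$. With probability at least $1-e^{-x}$,
$$\sup_t\lambda_{\max}(X_t)\le\sigma\sqrt{2T_0\log p}+\sigma_*\sqrt{2T_0x}.$$

*Proof.* Apply Itô's formula to $\theta^{-1}\log\operatorname{Tr}e^{\theta X}$. Its gradient is a density matrix $\varrho$, and its Hessian in direction $Y$ is at most $\theta\operatorname{Tr}\varrho Y^2$. So the drift is at most $\theta\sigma^2/2$ and the quadratic variation rate is at most $\sigma_*^2$. Use the exponential martingale inequality and optimize $\theta$. ∎

Fix an integer $t_1\le s_*$ and $Q\in\mathcal Q_{t_1}$. Put
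$$t_0=(t_1-D)_+,\qquad\mathcal I=[t_0,(t_1+1)\wedge\tau],\qquad j=\lceil n/M\rceil.$$
Let $\mu$ be the normalized restriction of $\pi_{t_0}$ to $Q$. For $t\in\mathcal I$ with $t\ge t_1$, (A) and (B) give $\pi_t\asymp\mu$ on $Q$.

For $T^\#\in\{T,T^\top,T^+\}$, define the error
$$\Xi^\#_t(a,b)=\frac{\big(T^\#_t-T^\#_{t_0}-\int_{t_0}^tT^\#\mathbf r\,T^\#ds\big)_{ab}}{\rho_{t_0}(a)\rho_{t_0}(b)}.\tag{7.1}$$

Call two sites *far* if their distance is at least $n\ell_{t_0}$. When $t_0=0$, call all pairs far. A tuple $(a_1,\dots,a_j)\in Q^j$ is *separated* if its entries are pairwise far. It is *good* if, in addition, $\|Y_{a_i}(t_0)\|\le j$ for all $i$. Put
$$F=\sum_i\frac{\rho_s(a_i)}{\rho_{t_0}(a_i)}\Delta_{a_i},\qquad y_s=\|F^{1/2}R\|^2=\|(\eta F)^{1/2}\operatorname{Im}G\,(\eta F)^{1/2}\|.$$
The function $\eta F$ is constant in time.

**Lemma 6.** Given the past at time $t_0$, each statement below fails for a fixed tuple with probability at most $e^{-3jD}$.

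- (a) For a separated tuple, $y\le4n$ on $\mathcal I$.
- (b) For a good tuple, $y\le2jD^3$ on $\mathcal I$.
- (c) For a good tuple whose entries are far from a fixed site $b$, we have $\sum_i|\Xi^\#(a_i,b)|\le j\delta^3$ on $\mathcal I$, for all three choices of $\#$.

*Proof of (a) and (b).* Let $y_0=2n$ in case (a) and $y_0=jD^3$ in case (b). If $t_0>0$, (C) makes the off-diagonal blocks negligible, so $y_{t_0}\le\max_i\|Y_{a_i}\|+1$. If $t_0=0$, then $y_{t_0}\le j$. Thus $y_{t_0}\le y_0$. Stop when $y$ reaches $2y_0$.

The matrix defining $y$ has dimension at most $jn$. Its drift has norm $\prec y_0/\sqrt n$. Its noise coefficients are $-\operatorname{Im}(F^{1/2}R\mathsf N_\alpha RF^{1/2})$. By Lemma 2, the $\tilde\gamma$ part contributes $\prec y_0^2/n$ to both variances in Lemma 5.

For the $\hat V$ part, the matrix variance is bounded by $F^{1/2}R\,(\hat S\langle RFR^*\rangle)\,R^*F^{1/2}$ and its counterpart with $R$ and $R^*$ exchanged. By (D), $\hat S\langle RFR^*\rangle\le3jD+z$, with $\|z\|_{L^2(Q')}\le n^{-98}$ on each box. The contribution of $z$ is at most $n\int z\langle R^*FR\rangle\,d\pi\le1$. Hence
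$$\sigma^2\le CjDy_0.$$

For the scalar variance, use $\operatorname{Im}(R\hat VR)=R^*R\hat VR+R^*\hat VR^*R$. With $\zeta=RF^{1/2}\xi$, we must bound $\sum_\alpha|(R^*\zeta)^*\hat V_\alpha\zeta|^2$. By (E), $\|P_cR^*\zeta\|^2/\pi_c\sqsubseteq D^4y$. The function $\|P_c\zeta\|^2/\pi_c$ has integral at most $y$ and is bounded by $n\langle RFR^*\rangle$. So (2.3) and (3.3) give
$$\sigma_*^2\prec y_0^2/n.$$

Lemma 5 with $x=4jD$ bounds the increase of $y$ by
$$CD\sqrt{jy_0\log n}+y_0M^{-1/3}=o(y_0).$$

*Proof of (c).* Stop also when one of the three sums reaches $j\delta^3$. Until then, (7.1) and $k*k\prec1$ give $\sum_i\hat k(a_i,b)\prec j$.

For phases $\theta_i\in\{\pm1,\pm i\}$, the normalized sum of the $\theta_iT^\#_{a_ib}$ is $\operatorname{tr}(F_\theta R_1\Delta R_2)$. Here $|F_\theta|\le F$, $\Delta=(\rho_s/\rho_{t_0})\Delta_b$, and $R_1,R_2\in\{R,R^*\}$. Consider differentiating $R_1$; the case of $R_2$ is symmetric. Put
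$$X=R_1\Delta^{1/2},\qquad Y=\Delta^{1/2}R_2F_\theta R_1.$$
Then $|Y|_2^2\prec jy\prec j^2$, $\langle XX^*\rangle\sqsubseteq3D$, and $\langle Y^*Y\rangle\prec nj\langle R_1^*FR_1\rangle$. By (2.3), (3.3) and Lemma 2, the quadratic variation rate is $\prec j^2/n$. The $\mathcal U$-drift is $\prec j/\sqrt n$.

The $\hat V\hat V$ cross variation is exactly the integrand subtracted in (7.1). The other cross variations are $\prec j/\sqrt n$ by Cauchy–Schwarz, because
$$\sum_\alpha|F^{1/2}R_1\hat V_\alpha X|_2^2\prec j,\qquad\sum_\alpha|F^{1/2}R_1\tilde\gamma_\alpha X|_2^2\prec j/n.$$
A union bound over the phases gives failure probability at most $e^{-4jD}+C4^j\exp(-\delta^6n^{1-o(1)})$. This is less than $e^{-3jD}$, since $\delta^6n\asymp M^{2/5}j$. ∎

### From tuples to sets

The measure $\mu$ is determined at time $t_0$. By Markov's inequality, w.o.p. the tuples violating any part of Lemma 6, for any $b$, have $\mu^{\otimes j}$-measure at most $e^{-jD}$.

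The sites not far from a given site have $\mu$-measure at most $Cn^2e^{-D}$. So if $\mu(X)\ge n^{-5000}$, the separated tuples in $X^j$ have measure at least $\frac12n^{-5000j}>e^{-jD}$. Thus **every such set $X$ contains a separated tuple obeying Lemma 6**. This includes sets $X$ that depend on the future.

Let $t\in\mathcal I$ with $t\ge t_1$. Since $\sum_iU_\xi(a_i)\le(1+o(1))y$, Lemmas 4 and 6 give
$$\mu\{U_\xi>5M\}\le n^{-5000},\qquad\mu\{U_\xi>3D^3\}+\mu\{|\Xi_t^\#(\cdot,b)|>\delta^3\}\le Cn^{-500}.\tag{7.2}$$
This holds simultaneously for all such $t$, all unit $\xi$ and all $b$. Since $U_\xi\le n$, **condition (E) is improved**.

On the exceptional set, bound the terms of (7.1) by (4.1) and (4.2). Hölder's inequality and interpolation give $\|\Xi_t^\#(\cdot,b)\|_{L^1}\prec\delta^3$. Now multiply the numerator of (7.1) by $\rho_t^{-1}$ on the left and $\mathbf r_t\rho_t$ on the right. Using (A), we get, in $\|\cdot\|_{\infty\to\infty}$,
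$$K_t=\tilde K_t+O_\prec(\delta^3),\qquad\tilde K_t=e^{-t}K_0+\int_0^te^{s-t}K_s^2\,ds.\tag{7.3}$$
Extending the integral from $t_0$ back to $0$ costs only $O(e^{-D})$.

The same equation holds for $K^+$, and it holds exactly for $\bar K^+$. Since $\|\bar K_s^+\|_{\infty\to\infty}\le Ce^{-s}$, the norm $p_t=\|K_t^+-\bar K_t^+\|_{\infty\to\infty}$ satisfies
$$p_t\le C\delta^2+C\int_0^te^{-s}p_s\,ds.$$
So $p_t\le C\delta^2$. This improves the last part of (D).

## 8. Homogenization over all scales

**Lemma 7.** Fix $t\le s_*$ and deterministic real functions $f,h$, bounded by one and each supported in a box of $\mathcal Q_t$. W.o.p. on $\{t\le\tau\}$,
$$\Big|\int h\,K_tf\,d\pi_t-\int h\,\bar K_tf\,d\bar\pi_t\Big|\le M^{-1}.$$

*Proof.* For $s<t$, put
$$\lambda=e^{s-t},\qquad\Pi=\operatorname{diag}\pi,\qquad\mathcal E=\Pi(1-K),\qquad\mathcal M=\lambda\Pi+(1-\lambda)\mathcal E.$$
As quadratic forms, $\mathcal E\ge0$, $\mathcal M\ge\lambda\Pi$ and $\mathcal M\ge\mathcal E/2$. Define $u,u',v,v'$ by
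$$u=\lambda f+(1-\lambda)v,\quad v=Ku,\qquad u'=\lambda h+(1-\lambda)v',\quad v'=K^\dagger u'.$$
All four functions are bounded by one. Moreover, $u^\top\mathcal Mu=\lambda\int uf\,d\pi\le C$, and likewise for $u'$. We study
$$\mathcal F_s=\lambda\int hv\,d\pi=\frac{\lambda^2}{1-\lambda}\,h^\top(\Pi\mathcal M^{-1}\Pi-\Pi)f.$$
Its limit as $s\uparrow t$ is $\int hK_tf\,d\pi_t$, and $\mathcal F_0=\int h\bar K_tf\,d\bar\pi_t$.

**Step 1: a Poincaré inequality.** For real $\phi$, put $e_\phi(a)=\sum_bK_{ab}(\phi_a-\phi_b)^2$. Then $\int e_\phi\,d\pi=2\phi^\top\mathcal E\phi$.

Let $a,a'$ lie in the union of two adjacent boxes. By (3.2), (4.3) and (B), $\sum_b\min(K_{ab},K_{a'b})\ge c$. Therefore
$$(\phi_a-\phi_{a'})^2\le C\big(e_\phi(a)+e_\phi(a')\big).\tag{8.1}$$
Let $\phi_Q$ be the mean of $\phi$ on $Q$, and put $p_Q(\phi)=\|[\cdot,Q]^{-10}(\phi-\phi_Q)\|_{L^2}$. Integrating (8.1) and chaining along paths of boxes gives
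$$\sum_Qp_Q(\phi)^2\le C\,\phi^\top\mathcal E\phi.\tag{8.2}$$

Define $o_Q(\phi)=\inf_c\sup_a[a,Q]^{-10}|\phi_a-c|$. By (4.2), $o_Q(K\phi)+o_Q(K^\dagger\phi)\prec p_Q(\phi)$. Also $\sum_Qo_Q(\lambda f)^2\le C\lambda$. Hence
$$\sum_Q\big(o_Q(u)^2+o_Q(u')^2\big)\prec1.\tag{8.3}$$

**Step 2: logarithmic continuity.** We claim that
$$\max_Qo_Q(u)^2\prec(1+t-s)^{-1}.\tag{8.4}$$
We may assume $t-s\ge\log^4n$. Put $w=\lceil e^{\log^3n}\rceil$ and $I=\lfloor\lambda^{-1/10}/w\rfloor$. In the grid of boxes, surround $Q$ by square rings of width $w$ and inner radius $iw$, for $1\le i\le I$. They fit in the torus, whose side contains at least $c\lambda^{-1/2}$ boxes.

Within ring $i$, the effective resistance between any two grid vertices is at most $C(i+\log w)$. The oscillation of $u$ on a box $Q'$ and its neighbors is at most $Co_{Q'}(u)$. Therefore
$$\big(\operatorname{osc}_{\text{ring }i}u\big)^2\le Ci\log w\sum_{Q'\subset\text{ring }i}o_{Q'}(u)^2.$$
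Divide by $i$, sum, and use (8.3). Since $\log I\asymp t-s$, some ring has squared oscillation $\prec(t-s)^{-1}$.

Let $\vartheta(a)$ be the mean exit time of the $K$-chain from the interior of this ring, and set $\vartheta=0$ elsewhere. For functions supported in that interior, chaining (8.1) gives $\|\phi\|_2^2\le C\lambda^{-1/5}\phi^\top\mathcal E\phi$. In particular $\vartheta$ is finite. Since $\vartheta^\top\mathcal E\vartheta=\int\vartheta\,d\pi$, we get $\|\vartheta\|_2\le C\lambda^{-3/10}$. Then (4.2) gives $\vartheta\le1+K\vartheta\prec\lambda^{-3/10}$.

We have $|(1-K)u|\le2\lambda$. By (C), a single step crosses the whole ring with probability at most $e^{-n}\le\lambda$. By optional stopping, the interior values of $u$ lie within $\lambda^{1/2}$ of the convex hull of its values on the ring. Sites more than $w$ boxes from $Q$ contribute at most $Cw^{-10}$ to $o_Q(u)$. This proves (8.4).

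**Step 3: the errors vanish on constants.** We can write $\Pi K=\eta T\mathbf r\rho$. The identities
$$T\mathbf r\rho=\rho,\qquad T^\top\mathbf r\rho=\rho,$$
with $\rho$ read as a vector, hold identically in $(H,\mathbf r)$. They say that $\mathcal E$ has zero row and column sums. So $\partial_\alpha\mathcal E$ and $\mathcal L_Q\mathcal E$ also have zero row and column sums.

Let $\mathbf r_Q$ be the part of $\mathbf r$ on edges assigned to $Q$. Define a derivation by
$$\mathcal D_Q\mathbf r=-\mathbf r_Q,\qquad\mathcal D_Q\rho=0,\qquad\mathcal D_QT=T\mathbf r_QT.$$
It preserves both identities. For example, $\mathcal D_Q(T\mathbf r\rho)=T\mathbf r_QT\mathbf r\rho-T\mathbf r_Q\rho=0$. Thus $\mathcal E^Q=(\mathcal L_Q-\mathcal D_Q)\mathcal E$ has zero row and column sums too. Note that $(\mathcal L_Q-\mathcal D_Q)\pi=\pi^Q$.

We claim that
$$\sum_{\alpha\in Q}\big|\Pi^{-1}(\partial_\alpha\mathcal E)\phi\big|^2(a)\prec\frac{o_Q(\phi)^2}n[a,Q]^{-\infty},\qquad|\phi'^\top\mathcal E^Q\phi|\prec\frac{o_Q(\phi)\,o_Q(\phi')}n,\tag{8.5}$$
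and that the first bound also holds for $\mathcal E^\top$. Subtracting constants and rescaling, we may assume $|\phi|,|\phi'|\le[\cdot,Q]^{10}$. The $\Pi$ part of $\mathcal E$ is covered by the formulas preceding (5.1). The other part is
$$\phi'^\top\Pi K\phi=\operatorname{tr}\big(\phi'R(\hat S\phi)R^*\big).$$

By (2.2), a derivative $\partial_\alpha$ acts in one of three ways:

- it multiplies $\phi'$ by $\operatorname{Im}\tilde\gamma_\alpha$;
- it multiplies $\phi$ by $\operatorname{Im}\gamma_\alpha$;
- it replaces $R$ by $-R\mathsf N_\alpha R$, or $R^*$ by the adjoint.

Lemma 2 therefore gives the first bound and its transpose.

The derivation $\mathcal D_Q$ removes the explicit $\mathbf r$-derivatives and the $\hat V\hat V$ cross variation. Every other cross variation has the form
$$\sum_{\alpha\in Q}\int\chi_\alpha\langle X\hat V_\alpha Y\rangle\,d\pi\qquad\text{or}\qquad\sum_{\alpha\in Q}\int\chi_\alpha\langle X\chi'_\alpha Y\rangle\,d\pi,$$
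with words $X,Y$ and small families $\chi,\chi'$. By Lemma 2 and Cauchy–Schwarz, each is $\prec1/n$.

The remaining terms contain one insertion of $\mathcal W^Q$ or $\beta^Q$. By Lemma 3 and (4.5),
$$|\operatorname{tr}\mathcal W^QX|\le|\mathcal W^Q[\cdot,Q]^p|_2\,|[\cdot,Q]^{-p}X|_2\prec1/n.$$
For $\beta^Q$, use Lemma 3 and the bound $|\langle X\rangle|\prec[\cdot,Q]^C$, valid for words with at least two letters. This proves (8.5).

**Step 4: Itô's formula.** The sum $\mathcal D=\sum_Q\mathcal D_Q$ satisfies $\mathcal D\Pi=-\Pi$ and $\mathcal DK=K^2-K$. Together with $\dot\lambda=\lambda$, this evolution preserves both $\lambda\Pi$ and $\lambda K(1-(1-\lambda)K)^{-1}$. It therefore preserves $\mathcal F$.

Under a perturbation $(\Pi+x\dot\Pi,\mathcal E+x\dot{\mathcal E})$, the resolvent expansion gives the following coefficients of $x$ and $x^2$ in $\mathcal F$:
$$\mathcal F^{(1)}=-u'^\top\dot{\mathcal E}u+\lambda\sum_a\dot\pi_az_a,\qquad\mathcal F^{(2)}=(1-\lambda)\,\zeta'^\top\mathcal M^{-1}\zeta.$$
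Here
$$z=\lambda hf+(1-\lambda)(hv+v'f-v'v),\quad\zeta=\lambda\dot\Pi(f-v)-\dot{\mathcal E}u,\quad\zeta'=\lambda\dot\Pi(h-v')-\dot{\mathcal E}^\top u'.$$
The drift of $\mathcal F$ is
$$\sum_Q\mathcal F^{(1)}[\pi^Q,\mathcal E^Q]+\sum_\alpha\mathcal F^{(2)}[\partial_\alpha\pi,\partial_\alpha\mathcal E].$$

By (4.2), $\sum_Q\sup_Q|v|^2\prec\|u\|_2^2\le C/\lambda$, and likewise for $v'$. Hence $|z|\le3$ and $\sum_Q\sup_Q|z|\prec1/\lambda$. By (5.1), (8.3) and (8.5), the first sum in the drift is $\prec1/n$.

For the second sum, put $\|\zeta\|_*=\sup_\phi\phi^\top\zeta/(\phi^\top\mathcal M\phi)^{1/2}$. Testing with $\phi=\mathcal M^{-1}\zeta$ shows that $|\zeta'^\top\mathcal M^{-1}\zeta|\le\|\zeta'\|_*\|\zeta\|_*$. Since $\partial_\alpha\mathcal E$ has zero column sums, (8.2) and (8.5) give
$$\sum_{\alpha\in Q}\|(\partial_\alpha\mathcal E)u\|_*^2\le C\sum_{\alpha\in Q}\big\|[\cdot,Q]^{10}\Pi^{-1}(\partial_\alpha\mathcal E)u\big\|_2^2\prec\frac{o_Q(u)^2}n.$$
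From $\mathcal M\ge\lambda\Pi$ we get
$$\sum_\alpha\|\lambda(\partial_\alpha\Pi)(f-v)\|_*^2\prec\frac\lambda n\|f-v\|_2^2\prec\frac1n.$$
The same bounds hold for $\zeta'$. So the whole drift is $\prec1/n$, and its time integral is $\prec M^{-10}$.

By (5.1) and (8.3)–(8.5), the quadratic variation rate is
$$\prec\frac1n\sum_Qo_Q(u)^2o_Q(u')^2+\frac\lambda n\prec\frac1{n(1+t-s)}.$$
Its time integral is $\prec1/n$, since $t\le n$. The martingale is therefore $\prec M^{-3/2}$, w.o.p. ∎

## 9. Closing the bootstrap and proving the theorem

### Improving the rest of (D)

We apply (5.2) and Lemma 7 to $N^C$ deterministic test functions for each value of one or two time parameters. By Fubini's theorem and Markov's inequality, w.o.p. they all hold outside a parameter set of Lebesgue measure at most $1/N$. They enter only under time integrals, and the quantities they bound are always $\prec1$. So this exceptional set is negligible, and we suppress it.

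Fix $t<\tau$ and $b$. Put
$$\varphi=\bar k_t(\cdot,b),\qquad\bar\varphi=\bar K_t\varphi,\qquad\varphi_s=\lambda\varphi+(1-\lambda)\bar\varphi,\qquad\lambda=e^{s-t}.$$
Then $\bar K_s\varphi_s=\bar\varphi$ and $\dot\varphi_s=\varphi_s-\bar\varphi$. Let $\epsilon_s=K_s\varphi_s-\bar\varphi$ for $s\in[(t-D)_+,t]$.

At the left endpoint, $\|\epsilon\|_\infty\le\delta^3$. Indeed, $\epsilon_0=0$. If $t>D$, use (4.2) and the fact that $\bar\varphi$ is $CD/\ell_t$-Lipschitz by (3.2).

By (7.3),
$$\frac d{ds}(\tilde K_s\varphi_s)=K_s\epsilon_s+O_\prec(\delta^3).$$
By (4.3),
$$|K_s\epsilon_s(a)|\prec\delta\|\epsilon_s\|_\infty+\Big|\int\bar h_s(a,\cdot)\,(K_s\varphi_s-\bar K_s\varphi_s)\,d\pi_s\Big|.$$
Split the test functions into boxes. Lemma 7, (5.2) and interpolation show that the last integral is $\prec M^{-1}$. Gronwall's inequality gives
$$\|K_t\varphi-\bar K_t\varphi\|_\infty\prec\delta^3.\tag{9.1}$$

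By (4.2),
$$(k*k)(a,b)=\int k(a,\cdot)\hat S\bar k(\cdot,b)\,d\pi+\int\bar k(a,\cdot)\hat Sk(\cdot,b)\,d\pi-\int\bar k(a,\cdot)\hat S\bar k(\cdot,b)\,d\pi+O_\prec(\delta^2).$$
Each of the three integrals equals $\bar\rho^{-2}r(\Theta S\Theta)_{ab}+O_\prec(\delta^3)$. For the first two, use (9.1) and its transposed version. For the third, use (4.3) and (5.2). The truncation in $\bar k$ is negligible, because it occurs only where $d\le e^{-cD}$. Thus
$$k*k=\bar\rho^{-2}\dot\Theta+O_\prec(\delta^2).$$

Insert this into (7.1), with $t_1=\lfloor t\rfloor$ and now any $t\le\tau$. If $t_0=0$, then $k_{t_0}=\bar\rho^{-2}\Theta_{t_0}$. If $t_0>0$, both are negligible for far pairs. By (A), (7.2) and (4.1),
$$|k_t(a,b)-\bar k_t(a,b)|\prec\delta^2$$
for all $a$ in a given box, outside a set of measure $Cn^{-500}$. On that set, the $L^4$ bound in (4.1) gives an $L^2$ contribution of at most $Cn^{-115}$. The same holds for rows. This improves (D) and **proves the Proposition**. ∎

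### Proof of the Theorem

Apply the Proposition to all $E$ in a grid of $[-2+\kappa,2-\kappa]$ with mesh at most $L^{-2}$. Put $\Lambda=\frac1{10}W^{-1+\varepsilon}\log N$.

The process $\log\rho(a)$ has total drift $\prec n^{-1/2}\log N$ and total quadratic variation $\prec n^{-1}\log N$. Also $dg=\rho(\sum_\alpha\gamma_\alpha\,dB_\alpha+\beta\,ds)$. Apply the exponential martingale inequality first to $\log\rho$ and then to $g$. With probability at least $1-N^{-A}$, for all grid energies, sites and times,
$$ce^{-\Lambda}\le\rho\le e^{\Lambda},\qquad|g|\le Ce^{2\Lambda}.$$

Take $s=s_*$, so that $r=L^{-2}$. Let $H_{s_*}\psi=E'\psi$, with $\|\psi\|=1$ and $|E'|\le2-\kappa$. Choose a grid energy with $|E-E'|\le r$. By (2.1),
$$\psi=G\,(E'-E-\mathbf rg)\,\psi.$$
Since $G\eta G^*=\operatorname{Im}G$, we have $\|P_aG\eta^{1/2}\|^2\le n\rho_a$. Therefore
$$\|P_a\psi\|^2\le n\rho_a\max_b\frac{r^2(1+\|g\|_\infty)^2}{\eta_b}\le Cnr\,e^{6\Lambda}\le C\,W^4N^{-1+W^{-1+\varepsilon}}.$$
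Finally, $H_{s_*}$ has the law of $\sqrt{1-L^{-2}}\,H$. This rescaling preserves eigenvectors and maps $[-2+\kappa,2-\kappa]$ into itself. ∎
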